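\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Stationary solutions of the Liouville equation]{Sharp global regularity for stationary solutions of the Liouville equation in higher dimensions}
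\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study stationary weak solutions of $-\Delta u=e^u$ in dimension $n\ge3$. Da Lio proved that for $n=3$ their singular set has dimension at most one. We show that in every dimension the singular set is $(n-3)$-rectifiable with locally finite Minkowski content, and that locally $\nabla u\in L^{3,\infty}$ and $e^u\in L^{3/2,\infty}$. The bounds depend only on the Dirichlet energy, and the exponents are optimal. The proof combines quantitative stratification with a new Morrey estimate. As an application we obtain universal interior bounds for all classical solutions of the Gelfand problem in star-shaped domains.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background}
Let $\Omega\subset\R^n$ be open. The Liouville equation
\begin{equation}\label{eq:L}
-\Delta u=e^u\qquad\text{in }\Omega
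\end{equation}
is the Euler--Lagrange equation of $\int(\frac12|\nabla u|^2-e^u)$. It arises in conformal geometry, in combustion and in the theory of isothermal gas spheres. For $n=2$, Brezis and Merle \cite{BM} proved that weak solutions are smooth and described how sequences of solutions blow up. For $n\ge3$ the equation is supercritical and has singular solutions. As for harmonic maps, it is then natural to require criticality under variations of the domain as well.

\begin{definition}
A function $u\in H^1_\loc(\Omega)$ with $e^u\in L^1_\loc(\Omega)$ is a weak solution if \eqref{eq:L} holds in the sense of distributions. It is a stationary solution if, in addition,
\begin{equation}\label{eq:stat}
\int_\Omega\Big(\frac12|\nabla u|^2-e^u\Big)\dv X-\sum_{i,j}\partial_iu\,\partial_ju\,\partial_iX^j\,dx=0
\qquad\text{for all }X\in C_c^1(\Omega,\R^n).
\end{equation}
\end{definition}

Every smooth solution is stationary. We write
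\[
\sing(u)=\{x\in\Omega:\ u\text{ is not essentially bounded above in any neighborhood of }x\}.
\]
This set is relatively closed, and $u$ is smooth on its complement. The two results closest to ours are the following.

\begin{theorem}[Da Lio \cite{DaLio}]\label{thm:DL}
If $n=3$ and $u$ is a stationary solution, then $\dim_{\cH}\sing(u)\le1$.
\end{theorem}

\begin{theorem}[Wang \cite{Wang}]
If $u$ is a stable weak solution, then $\dim_{\cH}\sing(u)\le n-10$.
\end{theorem}

Da Lio and Hyder \cite{DH} later refined the estimates behind Theorem \ref{thm:DL} and carried out a blow-up analysis, again for $n=3$. To our knowledge, without stability no partial regularity theorem was available for $n\ge4$, and it was not known whether the singularities are isolated for $n=3$.

Much more is known for the power nonlinearity $|u|^{p-1}u$; see Pacard \cite{Pacard} and Fu, Wang and Zhang \cite{FWZ}. There, as for harmonic maps, the monotonicity formula bounds the scaled energy on all small balls. For \eqref{eq:L} the monotone quantity contains the mean value of $u$ and is not bounded below. It allows $r^{2-n}\int_{B_r}|\nabla u|^2$ to grow like $\log(1/r)$. Moreover, planar solutions produce concentration along sets of codimension two. For stationary harmonic maps, which also concentrate in codimension two, Jiang, Li and Yu \cite{JLY} recently showed that the singular set need not have codimension three.

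\subsection{Main results}
We prove that for \eqref{eq:L} the singular set always has codimension at least three. From now on $n\ge3$, and for $\Lambda>0$ we set
\[
\cS_\Lambda=\Big\{u:\ u\text{ is a stationary solution in }B_4\subset\R^n,\ \int_{B_4}|\nabla u|^2\le\Lambda\Big\}.
\]

\begin{theorem}[Integrability estimates]\label{thm:int}
There is $C=C(n,\Lambda)$ such that every $u\in\cS_\Lambda$ satisfies
\[
\|\nabla u\|_{L^{3,\infty}(B_1)}+\|\nabla^2u\|_{L^{3/2,\infty}(B_1)}+\|e^u\|_{L^{3/2,\infty}(B_1)}\le C .
\]
\end{theorem}

This will follow from an estimate for the regularity scale. For $x\in B_3$ define
\[
r_u(x)=\sup\{0<r\le1:\ e^u\le r^{-2}\text{ a.e. in }B_r(x)\},\qquad \mathcal B_r(u)=\{x\in B_3:\ r_u(x)<r\},
\]
with $\sup\emptyset=0$. The function $r_u$ is $1$-Lipschitz and vanishes exactly on $\sing(u)\cap B_3$.

\begin{theorem}[Volume estimate]\label{thm:vol}
There is $C=C(n,\Lambda)$ such that every $u\in\cS_\Lambda$ satisfies
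\[
\Vol\big(T_r(\mathcal B_r(u))\cap B_1\big)\le Cr^3\qquad\text{for all }0<r<1 .
\]
The set $\sing(u)\cap B_1$ is $(n-3)$-rectifiable and $\cH^{n-3}(\sing(u)\cap B_1)\le C$. In particular, if $n=3$, it has at most $C$ points.
\end{theorem}

A consequence is a compactness theorem of Brezis--Merle type.

\begin{theorem}[Compactness]\label{thm:cpt}
Let $\Omega$ be connected, and let $u_j$ be stationary solutions with $\nabla u_j$ bounded in $L^2_\loc(\Omega)$. Along a subsequence, one of the following holds.

(1) $u_j\to-\infty$ locally uniformly.

(2) There is a stationary solution $u$ such that $u_j\to u$ in $W^{1,p}_\loc(\Omega)$ for all $p<3$ and in $C^\infty_\loc(\Omega\setminus\sing(u))$, and $e^{u_j}\to e^u$ in $L^q_\loc(\Omega)$ for all $q<3/2$.
\end{theorem}

For the Gelfand problem in a star-shaped domain the energy bound is automatic. We therefore get estimates for all solutions, whatever their Morse index.

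\begin{corollary}\label{cor:G}
Let $\Omega\subset\R^n$ be smooth, bounded and star-shaped, and let $\Omega'\Subset\Omega$. Every classical solution of
\begin{equation}\label{eq:G}
-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad\lambda>0,
\end{equation}
satisfies $\|\nabla u\|_{L^{3,\infty}(\Omega')}+\|\lambda e^u\|_{L^{3/2,\infty}(\Omega')}\le C(\Omega,\Omega')$. Every sequence of solutions with $\lambda_j\to\lambda>0$ has a subsequence converging in $H^1_\loc(\Omega)$ to a weak solution. The convergence is smooth outside a relatively closed $(n-3)$-rectifiable set of locally finite $\cH^{n-3}$ measure.
\end{corollary}

All these results rest on the next theorem, which rules out the logarithmic growth described above.

\begin{theorem}[Morrey estimate and $\ep$-regularity]\label{thm:mor}
There are positive constants $C$ and $\ep$, depending only on $n$ and $\Lambda$, such that the following hold for every $u\in\cS_\Lambda$.

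(1) $r^{2-n}\int_{B_r(x)}(|\nabla u|^2+e^u)\le C$ for all $x\in B_2$ and $0<r\le1$.

(2) If $\int_{B_3}e^u\le\ep$, then $u$ is smooth and nonpositive in $B_2$.
\end{theorem}

Our strategy is the one used by He, Xiang and Zheng \cite{HXZ} for fractional harmonic maps, which goes back to Cheeger and Naber \cite{CN}. One shows that a solution with too many approximate symmetries has a large regularity scale. One then uses a monotone quantity to bound the volume of the set where this scale is small, and integrability follows. To reach the endpoint exponents we use the refinement of this method by Naber and Valtorta \cite{NV17,NV18}; see also \cite{HXZ2} for the fractional case. Section \ref{sec:strat} adapts these known arguments.

The new ingredient, proved in Section \ref{sec:mono}, is what makes the method applicable. Suppose that the scaled mean of $u$ on a ball equals $-K$, with $K$ large. The monotonicity formula bounds the scaled Dirichlet energy by $CK$. It also keeps the scaled means below $-c\sqrt K$ during the next $K^{3/2}$ scales. Hence almost no mass of $e^u$ lies where $u\le K^{3/2}$, while the energy bound leaves mass at most $CK/K^{3/2}$ for the higher levels. So the mass is small, and this smallness propagates to all finer scales.

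The exponents in our theorems cannot be improved. Write $x=(x',x'')\in\R^3\times\R^{n-3}$ and let $u(x)=\log(2/|x'|^2)$. This is a weak solution. It is stationary, because the boundary term of \eqref{eq:stat} on $\{|x'|=\rho\}$ is a constant multiple of $\rho^{-2}\int X\cdot x'/|x'|$, which tends to zero with $\rho$. Its singular set is an $(n-3)$-plane, $\nabla u\notin L^3_\loc$ and $e^u\notin L^{3/2}_\loc$. Nor can the bound on the Dirichlet energy be replaced by a bound on $\int e^u$. Indeed, the solutions $\log\big(8\rho^2/(\rho^2+x_1^2+x_2^2)^2\big)$ have locally bounded mass and concentrate on an $(n-2)$-plane as $\rho\to0$.

\medskip
\noindent\textbf{Notation.}

$\bullet$ $B_r(x)$ is an open ball in $\R^n$, $B_r=B_r(0)$, and $\sigma=\cH^{n-1}(\partial B_1)$.

$\bullet$ $T_r(A)$ is the open $r$-neighborhood of a set $A$.

$\bullet$ $u_{x,r}(y)=u(x+ry)+2\log r$. This rescaling preserves stationary solutions.

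$\bullet$ $\nabla_Vu$ is the orthogonal projection of $\nabla u$ onto a subspace $V$.

$\bullet$ $C$ and $c$ denote positive constants depending only on $n$ and $\Lambda$. We write $C(n)$ for a dimensional constant.

\section{Monotonicity formula and $\ep$-regularity}\label{sec:mono}

Fix a smooth nonincreasing function $\psi\ge0$ on $[0,\infty)$ that is constant on $[0,1/2]$ and vanishes on $[1,\infty)$. Put $\varphi=\psi^2$, and normalize so that $-\int\varphi'(t)t^{n-2}dt=1$. Let
\[
\Phi_{x,r}(y)=\varphi\Big(\frac{|y-x|}r\Big),\qquad
dm_{x,r}(y)=-r^{1-n}\varphi'\Big(\frac{|y-x|}r\Big)\frac{dy}{|y-x|}.
\]
The measure $m_{x,r}$ has mass $\sigma$. Its density is bounded by $Cr^{-n}$ and vanishes outside $B_r(x)$. Define
\[
D(x,r)=\frac{r^{2-n}}2\int\Phi_{x,r}|\nabla u|^2,\qquad
\theta(x,r)=r^{2-n}\int\Phi_{x,r}e^u,\qquad
\bar u(x,r)=\frac1\sigma\int u\,dm_{x,r},
\]
\[
v(x,r)=\bar u(x,r)+2\log r,\qquad \W(x,r)=D(x,r)-\theta(x,r)+2\sigma v(x,r).
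\]
The quantities $D,\theta,v,\W$ are invariant under the rescaling $u\mapsto u_{x,r}$. By Jensen's inequality,
\begin{equation}\label{eq:jensen}
e^{v(x,r)}\le Cr^{2-n}\int_{B_r(x)}e^u .
\end{equation}
Testing \eqref{eq:L} with $\Phi_{x,r}$ and using $|\varphi'|\le C\sqrt\varphi$, we get
\begin{equation}\label{eq:thetaD}
\theta\le C\sqrt D,\qquad\text{and hence}\qquad \tfrac12D-C\le D-\theta\le D .
\end{equation}

The following is a smoothed form of the known monotonicity formula for \eqref{eq:L}; cf. \cite{DaLio}.

\begin{lemma}[Monotonicity formula]\label{lem:mono}
If $u$ is a stationary solution in a neighborhood of $\overline{B_r(x)}$, then
\begin{equation}\label{eq:vprime}
r\partial_rv=2-\theta/\sigma,
\end{equation}
\begin{equation}\label{eq:mono}
r\partial_r\W=\int|(y-x)\cdot\nabla u+2|^2\,dm_{x,r}\ \ge\ \sigma(r\partial_rv)^2 .
\end{equation}
Consequently, for $0<a<r/2$,
\begin{equation}\label{eq:drop}
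\int_{B_{r/2}(x)\setminus B_a(x)}\frac{|(y-x)\cdot\nabla u+2|^2}{|y-x|^n}\,dy\le\W(x,r)-\W(x,a).
\end{equation}
\end{lemma}

\begin{proof}
Let $x=0$. By the equation,
\[
\sigma r\partial_r\bar u=\int y\cdot\nabla u\,dm_{0,r}=-r^{2-n}\int\nabla\Phi_{0,r}\cdot\nabla u=-\theta ,
\]
which is \eqref{eq:vprime}. The choice $X=\Phi_{0,r}(y)\,y$ in \eqref{eq:stat} gives
\[
r\partial_r(D-\theta)=\int(y\cdot\nabla u)^2dm_{0,r}-2\theta .
\]
Therefore $r\partial_r\W=\int(y\cdot\nabla u)^2dm_{0,r}-4\theta+4\sigma$, which is the identity in \eqref{eq:mono}. The inequality follows from Cauchy--Schwarz, since $\int(y\cdot\nabla u+2)\,dm_{0,r}=\sigma r\partial_rv$. Finally, the density of $\int_a^rm_{0,s}\,ds/s$ equals $|y|^{-n}$ on $\{a\le|y|\le r/2\}$. This gives \eqref{eq:drop}.
\end{proof}

In the rest of this section $u\in\cS_\Lambda$. For $x\in B_3$, \eqref{eq:jensen} and \eqref{eq:thetaD} give $\W(x,1/2)\le C$. By monotonicity and \eqref{eq:thetaD}, for $x\in B_3$ and $0<r\le1/2$,
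\begin{equation}\label{eq:basic}
2\sigma v(x,r)-C\le\W(x,r)\le C,\qquad v(x,r)\le C,\qquad D(x,r)\le C(1+|v(x,r)|).
\end{equation}
By \eqref{eq:mono}, $\sigma|v(x,r)-v(x,\rho)|^2\le\log(r/\rho)\,(\W(x,r)-\W(x,\rho))$. Together with \eqref{eq:basic}, this yields
\begin{equation}\label{eq:slow}
|v(x,r)-v(x,\rho)|^2\le C\log(r/\rho)\,\big(1+|v(x,\rho)|\big),\qquad x\in B_3,\ 0<\rho\le r\le1/2 .
\end{equation}
Note that the right-hand side involves $v$ at the \emph{smaller} radius. Thus $v$ needs many scales to climb from a very negative value to a moderate one.

\begin{lemma}[Smallness of the mass]\label{lem:key}
There is $K_1=K_1(n,\Lambda)$ with the following property. Let $x\in B_{5/2}$, $0<r\le1/32$ and $K:=-v(x,r)\ge K_1$. Then
\begin{equation}\label{eq:key1}
r^{2-n}\int_{B_{2r}(x)}|\nabla u|^2\le CK,\qquad v(y,r)\le-K/2\quad\text{for all }y\in B_r(x),
\end{equation}
and
\begin{equation}\label{eq:key2}
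r^{2-n}\int_{B_r(x)}e^u\le CK^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Rescale so that $x=0$ and $r=1$. Then \eqref{eq:basic} and \eqref{eq:slow} hold for all centers in $B_1$ and all radii up to $16$. We take $K_1$ as large as the argument requires.

By \eqref{eq:slow}, $|v(0,16)|\le2K$. Hence $D(0,16)\le CK$ and $\int_{B_2}|\nabla u|^2\le CK$. By Poincar\'e's inequality, $|v(y,1)+K|\le C\sqrt K$ for $y\in B_1$. This proves \eqref{eq:key1}.

Let $N=\lceil K^{3/2}\rceil$. We claim that, with $b=c\sqrt K$ and $c>0$ small,
\begin{equation}\label{eq:claim}
v(y,\rho)\le-b\qquad\text{for all }y\in B_1,\ e^{-N}\le\rho\le1 .
\end{equation}
This is clear if $v(y,\rho)\le-K/4$. Otherwise $|v(y,1)-v(y,\rho)|\ge K/4$, and \eqref{eq:slow} gives
\[
K^2/16\le CN\big(1+|v(y,\rho)|\big).
\]
Since $v(y,\rho)\le C$ and $K$ is large, \eqref{eq:claim} follows. We may assume that $2\le b\le N$.

We now split $\int_{B_1}e^u$ according to the value of $u$. The set $\{u\le-b/2\}$ contributes at most $Ce^{-b/2}$.

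Let $t\in\{0,1,\dots,N\}$ and $\rho=e^{-t}$. Cover $B_1$ by balls $B_\rho(y_i)$ with $y_i\in B_1$ and bounded overlap. By \eqref{eq:claim}, $\bar u(y_i,\rho)\le2t-b$. The inequalities of Chebyshev and Poincar\'e give
\[
\big|\{u>2t-b/2\}\cap B_1\big|\le\sum_i\int_{B_\rho(y_i)}|u-\bar u(y_i,\rho)|^2\le C\rho^2\int_{B_2}|\nabla u|^2\le CKe^{-2t}.
\]
Hence the set $\{2t-b/2<u\le2t+2-b/2\}$ contributes at most $CKe^{-b/2}$. These $N+1$ sets cover $\{-b/2<u\le N\}$.

It remains to treat $\{u>N\}$. Let $\zeta\in C_c^\infty(B_2)$ be nonnegative with $\zeta=1$ on $B_1$. The function $\zeta(u+K)_+$ is an admissible test function in \eqref{eq:L}, by truncation and monotone convergence. Since $\bar u(0,1)=-K$, Poincar\'e's inequality gives
\[
N\int_{B_1\cap\{u>N\}}e^u\le\int\zeta(u+K)_+e^u=\int\nabla u\cdot\nabla\big(\zeta(u+K)_+\big)\le C\int_{B_2}|\nabla u|^2\le CK .
\]
Altogether,
\[
\int_{B_1}e^u\le CNKe^{-b/2}+CK/N\le CK^{-1/2}.\qedhere
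\]
\end{proof}

The last step of the next proof uses the following classical fact \cite[Lemma 7.20]{GT}. Suppose $f\ge0$ vanishes outside $B_1$ and $\int_{B_s(z)}f\le As^{n-2}$ for all balls. Then the Newtonian potential $w$ of $f$ satisfies
\begin{equation}\label{eq:GT}
\int_{B_1}\exp\Big(\frac{w}{C(n)A}\Big)\le C(n).
\end{equation}

\begin{proposition}[$\ep$-regularity]\label{prop:eps}
There is $K_0=K_0(n,\Lambda)>0$ such that, if $x\in B_2$, $0<r\le1/32$ and $v(x,r)\le-K_0$, then
\[
u+2\log r\le\tfrac14v(x,r)\qquad\text{a.e. in }B_{r/4}(x).
\]
In particular $r_u(x)\ge r/4$.
\end{proposition}

\begin{proof}
Rescale so that $x=0$ and $r=1$. Let $K=-v(0,1)\ge K_0$, where $K_0\ge2K_1$ is large. Fix $y\in B_1$. By \eqref{eq:key1}, $v(y,1)\le-K/2$. Whenever $s\le1$ and $v(y,s)\le-K/2$, Lemma \ref{lem:key} gives $\theta(y,s)\le CK^{-1/2}<\sigma$, so that $s\partial_sv(y,s)>1$ by \eqref{eq:vprime}. By continuity, $v(y,s)\le-K/2$ for all $s\in(0,1]$. Using Lemma \ref{lem:key} again,
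\[
s^{2-n}\int_{B_s(y)}e^u\le CK^{-1/2}\qquad\text{for all }y\in B_1,\ 0<s\le1 .
\]
Thus \eqref{eq:GT} applies to $f=e^u\chi_{B_1}$ with $A=CK^{-1/2}$. For $K_0$ large we obtain $\|e^w\|_{L^n(B_1)}\le C$.

The function $h=u-w$ is harmonic in $B_1$, and $h\le u$. By \eqref{eq:key1} and Poincar\'e's inequality,
\[
\sup_{B_{1/2}}(h+K)\le C\int_{B_1}(u+K)_+\le C\sqrt K .
\]
So $h\le-K/2$ in $B_{1/2}$, and $\|f\|_{L^n(B_{1/2})}\le C$. Since also $\|f\|_{L^1}\le C$, we have $w\le C$ in $B_{1/4}$. Therefore $u\le-K/2+C\le-K/4$ in $B_{1/4}$.
\end{proof}

In view of \eqref{eq:basic}, there is $C_*=C_*(n,\Lambda)$ such that, for $x\in B_2$ and $0<r\le1/32$,
\begin{equation}\label{eq:lower}
r_u(x)<r/4\quad\Longrightarrow\quad v(x,r)>-K_0\ \text{ and }\ \W(x,r)\ge-C_* .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mor}]
(1) By \eqref{eq:thetaD} it suffices to prove that $D(x,r)\le C$ for $x\in B_2$ and $0<r\le2$. This is clear for $r\ge1/32$. If $r<1/32$ and $v(x,r)\ge-K_0$, it follows from \eqref{eq:basic}.

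In the remaining case, let $r'\in[r,1/32]$ be the largest radius such that $v(x,\cdot)\le-K_0$ on $[r,r']$. Either $v(x,r')=-K_0$ or $r'=1/32$. In both cases $D(x,r')\le C$. By Proposition \ref{prop:eps}, $|\Delta u|\le(r')^{-2}$ in $B_{r'/4}(x)$. Interior estimates then give $|\nabla u|\le C/r'$ in $B_{r'/8}(x)$. Hence $D(x,r)\le C$ if $r\le r'/8$. If $r>r'/8$, then $D(x,r)\le8^{n-2}D(x,r')\le C$.

(2) By \eqref{eq:jensen}, $v(x,1/32)\le\log(C\ep)$ for every $x\in B_2$. For $\ep$ small, Proposition \ref{prop:eps} gives $u\le0$ near $x$.
\end{proof}

\section{Quantitative stratification and volume estimates}\label{sec:strat}

In this section $n\ge4$, $k=n-3$, $R_0=2^{-7}$ and $u\in\cS_\Lambda$. The case $n=3$ is reduced to $n=4$ in Section \ref{sec:proofs}.

\begin{definition}[Quantitative symmetry]
We say that $u$ is $(j,\ep)$-invariant on $B_s(x)$ if there is a $j$-dimensional subspace $V$ with $s^{2-n}\int_{B_s(x)}|\nabla_Vu|^2\le\ep$. The homogeneity defect of $u$ on $B_s(x)$ is
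\[
F(x,s)=s^{-n}\int_{B_s(x)}|(z-x)\cdot\nabla u(z)+2|^2\,dz .
\]
\end{definition}

By Theorem \ref{thm:mor}, $F(x,s)\le C$ for $x\in B_2$ and $s\le1$. By Fubini's theorem, $\int_\rho^RF(x,s)\,ds/s$ is at most the integral of $|(z-x)\cdot\nabla u+2|^2\max\{|z-x|,\rho\}^{-n}$ over $B_R(x)$. Split this integral at $|z-x|=\eta\rho$ and use \eqref{eq:drop}. For $x\in B_2$, $0<\rho<R\le1/4$ and $0<\eta\le1$, we obtain
\begin{equation}\label{eq:F}
\int_\rho^RF(x,s)\frac{ds}s\le\W(x,2R)-\W(x,\eta\rho)+C\eta^n .
\end{equation}

We also need the dependence of $\W$ on the center. For a unit vector $\xi$, \eqref{eq:stat} with $X=\Phi_{x,r}\xi$ gives
\[
\xi\cdot\nabla_x(D-\theta)=-r^{2-n}\int\partial_\xi u\,\nabla\Phi_{x,r}\cdot\nabla u .
\]
Moreover $\sigma\,\xi\cdot\nabla_xv=\int\partial_\xi u\,dm_{x,r}$. Hence, by Theorem \ref{thm:mor},
\begin{equation}\label{eq:gradW}
|\xi\cdot\nabla_x\W(x,r)|\le\frac Cr\Big(r^{2-n}\int_{B_r(x)}|\partial_\xi u|^2\Big)^{1/2}\le\frac Cr,\qquad x\in B_2,\ r\le1/2 .
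\end{equation}

The next two lemmas are proved by compactness, using the following observation.

\begin{remark}\label{rem:limit}
Let $u_j\in\cS_\Lambda$, $x_j\in B_2$ and $0<s_j\le1/32$ satisfy $r_{u_j}(x_j)/s_j\to0$. Then a subsequence of $(u_j)_{x_j,s_j}$ converges weakly in $H^1(B_4)$ to a function $u_\infty$. There are no smooth coordinates near $0$ in which $u_\infty$ is the sum of a smooth function and a function of two variables.
\end{remark}

\begin{proof}
By \eqref{eq:basic} and \eqref{eq:lower}, for each fixed $t\in(0,1]$ we have $-K_0<v_{u_j}(x_j,ts_j)\le C$ when $j$ is large. With Theorem \ref{thm:mor}, this gives the bound in $H^1(B_4)$. In the limit, $v_{u_\infty}(0,t)\ge-K_0$ for all $t\in(0,1]$. If $u_\infty$ had the stated form, Trudinger's inequality in the plane would give $e^{u_\infty}\in L^n$ near $0$. Then \eqref{eq:jensen} and H\"older's inequality would give $\exp v_{u_\infty}(0,t)=O(t)$, a contradiction.
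\end{proof}

\begin{lemma}[Symmetry implies regularity]\label{lem:sym}
There is $\ep_1=\ep_1(n,\Lambda)>0$ such that, if $x\in B_2$, $s\le1/32$ and $u$ is $(n-2,\ep_1)$-invariant on $B_s(x)$, then $r_u(x)\ge\ep_1s$.
\end{lemma}

\begin{proof}
Otherwise we find a sequence as in Remark \ref{rem:limit} whose limit satisfies $\nabla_Vu_\infty=0$ in $B_1$ for some $(n-2)$-dimensional subspace $V$. Then $u_\infty$ is a function of two variables near $0$, which is impossible.
\end{proof}

\begin{lemma}[Quantitative cone splitting]\label{lem:cone}
Given $\tau,\eta,\delta\in(0,1)$, there is $\delta'\in(0,\delta)$, depending only on $n,\Lambda,\tau,\eta,\delta$, with the following property. Let $x\in B_{3/2}$, $s\le R_0$ and $E\in\R$ satisfy
\[
r_u(x)<\delta's\qquad\text{and}\qquad\W(x,\eta s)\le E-\delta .
\]
Then the set
\[
H=\{y\in B_{2s}(x):\ \W(y,16s)\le E,\ \W(y,\delta's)\ge E-\delta'\}
\]
is contained in $T_{\tau s}(L)$ for some affine subspace $L$ of dimension $k-1$.
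\end{lemma}

\begin{proof}
Suppose the statement fails with $\delta'=1/j$ for all large $j$. Rescale each counterexample so that $x=0$ and $s=1$, and denote the data by $u_j$, $E_j$, $H_j$. There are points $y^j_0,\dots,y^j_k\in H_j$, each at distance at least $\tau$ from the affine span of the preceding ones. By \eqref{eq:drop} and the bound $F\le C$,
\[
\int_{B_4}|(z-y^j_i)\cdot\nabla u_j+2|^2\,dz\le C/j,\qquad i=0,\dots,k .
\]
Let $V_j$ be spanned by the vectors $y_i^j-y_0^j$. Taking differences, we get $\int_{B_4}|\nabla_{V_j}u_j|^2\to0$.

Along a subsequence, $y^j_0\to y_0$, $V_j\to V$ and $u_j\rightharpoonup u_\infty$ as in Remark \ref{rem:limit}. Then $\nabla_Vu_\infty=0$ and $(z-y_0)\cdot\nabla u_\infty=-2$. Let $z'$ be the projection of $z-y_0$ onto $V^\perp\cong\R^3$. Away from $y_0+V$, the function $u_\infty+2\log|z'|$ locally depends only on $z'/|z'|\in\mathbb S^2$. By Remark \ref{rem:limit}, we must have $0\in y_0+V$.

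Hence there are points $p_j\in y_0^j+V_j$ with $p_j\to0$. Integrate \eqref{eq:gradW} along the segments $[0,p_j]$ and $[p_j,y_0^j]$. The first segment shrinks to a point, and the second is parallel to $V_j$. So $\W_{u_j}(0,\eta)-\W_{u_j}(y^j_0,\eta)\to0$. This is a contradiction, since $\W_{u_j}(0,\eta)\le E_j-\delta$, while $\W_{u_j}(y_0^j,\eta)\ge E_j-1/j$ for $j\ge1/\eta$.
\end{proof}

For a finite measure $\mu$ on $\R^n$, define
\[
\beta_\mu^2(x,s)=s^{-k-2}\inf_L\int_{B_s(x)}\dist(y,L)^2\,d\mu(y),
\]
where $L$ ranges over the $k$-dimensional affine subspaces. The computation in the next lemma is due to Naber and Valtorta \cite{NV17}.

\begin{lemma}[Best approximation]\label{lem:beta}
If $x\in B_2$, $s\le1/32$ and $r_u(x)<\ep_1s$, then every finite measure $\mu$ satisfies
\[
\beta^2_\mu(x,s)\le Cs^{-k}\int_{B_s(x)}F(y,2s)\,d\mu(y).
\]
\end{lemma}

\begin{proof}
Rescale so that $x=0$ and $s=1$, and restrict $\mu$ to $B_1$. We may assume $\mu\ne0$. Let $\bar y$ be its barycenter. Let $\lambda_1\ge\dots\ge\lambda_n\ge0$ be the eigenvalues of $\int(y-\bar y)\otimes(y-\bar y)\,d\mu$, with orthonormal eigenvectors $\xi_i$. Then $\beta_\mu^2(0,1)\le3\lambda_{k+1}$. Since $\int(y-\bar y)\,d\mu=0$, for a.e. $z$ we have
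\[
\lambda_i\,\partial_{\xi_i}u(z)=-\int\big((y-\bar y)\cdot\xi_i\big)\big((z-y)\cdot\nabla u(z)+2\big)\,d\mu(y).
\]
By Cauchy--Schwarz, $\lambda_i|\partial_{\xi_i}u(z)|^2\le\int|(z-y)\cdot\nabla u(z)+2|^2d\mu(y)$. Integrate over $z\in B_1$ and sum over $i\le k+1=n-2$. With $V=\operatorname{span}\{\xi_1,\dots,\xi_{n-2}\}$, this gives
\[
\lambda_{k+1}\int_{B_1}|\nabla_Vu|^2\le C\int F(y,2)\,d\mu(y).
\]
By Lemma \ref{lem:sym}, the integral on the left exceeds $\ep_1$.
\end{proof}

We use the discrete Reifenberg theorem in the following rescaled form.

\begin{theorem}[{\cite[Theorem 3.4]{NV17}}]\label{thm:reif}
There are positive constants $\delta_0(n)$ and $C_0(n)$ with the following property. Let $B_{\rho_i}(y_i)$ be finitely many disjoint balls with $\rho_i\le t$, and let $\mu=\sum\rho_i^k\delta_{y_i}$. Suppose that
\[
\int_{B_a(z)}\int_0^a\beta_\mu^2(y,s)\frac{ds}s\,d\mu(y)\le\delta_0a^k\qquad\text{for all }z\in\R^n,\ 0<a\le2t .
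\]
Then $\mu(B_t(z))\le C_0t^k$ for all $z\in\R^n$.
\end{theorem}

\begin{lemma}[Packing]\label{lem:pack}
There are $\delta,\eta\in(0,1)$, depending only on $n$ and $\Lambda$, with the following property. Let $R\le R_0$, and let $B_{\rho_i}(y_i)$ be finitely many disjoint balls with $y_i\in B_{3/2}$ and
\[
\rho_i\le R,\qquad r_u(y_i)<\ep_1\rho_i,\qquad\W(y_i,8R)-\W(y_i,\eta\rho_i)\le\delta .
\]
Then $\sum_{y_i\in B_R(z)}\rho_i^k\le C_0R^k$ for all $z\in\R^n$.
\end{lemma}

\begin{proof}
For $t\in\{2^{-l}R:\ l=0,1,\dots\}$ put $\mu_t=\sum_{\rho_i\le t}\rho_i^k\delta_{y_i}$. We prove by upward induction on $t$ that $\mu_t(B_t(z))\le C_0t^k$ for all $z$. For small $t$ this is trivial, because $\mu_t=0$. Assume it for all values smaller than $t$.

We first claim that, if $s\le4t$ and $B_s(z)$ contains at least two atoms of $\mu_t$, then
\begin{equation}\label{eq:rough}
\mu_t(B_s(z))\le C(n)s^k .
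\end{equation}
By disjointness, all atoms in $B_s(z)$ have $\rho_i<2s$. Choose $t'=2^{-l}R$ in $(s/32,s/16]$. By the inductive hypothesis, the atoms with $\rho_i\le t'$ have total mass at most $C(n)s^k$. By disjointness, there are at most $C(n)$ others. This proves \eqref{eq:rough}.

Now fix $z$ and $a\le2t$. Let $y$ be an atom of $\mu_t$ and let $s\le a$. If $B_s(y)$ contains no other atom, then $\beta_{\mu_t}(y,s)=0$. Otherwise every atom $y_i\in B_s(y)$, including $y$, has $\rho_i<s$. In that case Lemma \ref{lem:beta} applies on $B_s(y)$, and \eqref{eq:rough} applies on $B_{2s}(y_i)$. By Fubini's theorem and \eqref{eq:F},
\begin{align*}
\int_{B_a(z)}\int_0^a\beta^2_{\mu_t}(y,s)\frac{ds}s\,d\mu_t(y)
&\le C\sum_{y_i\in B_{2a}(z),\ \rho_i\le t}\rho_i^k\int_{\min\{\rho_i,a\}}^aF(y_i,2s)\frac{ds}s\\
&\le C(\delta+\eta^n)\,\mu_t(B_{2a}(z)).
\end{align*}
If the left-hand side is not zero, then $B_{2a}(z)$ contains two atoms. So by \eqref{eq:rough} it is at most $C(\delta+\eta^n)a^k$. For $\delta$ and $\eta$ small, Theorem \ref{thm:reif} completes the induction.
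\end{proof}

\begin{proposition}[Covering]\label{prop:cover}
There are positive constants $c_1$ and $C$, depending only on $n$ and $\Lambda$, such that for all $0<r\le R\le R_0$ and $z\in\R^n$ the set
\[
\{x\in B_{3/2}\cap B_R(z):\ r_u(x)<c_1r\}
\]
can be covered by $C(R/r)^k$ balls of radius $r$.
\end{proposition}

\begin{proof}
Take $\delta,\eta$ from Lemma \ref{lem:pack}. Let $\tau=\tau(n)\in(0,1)$ be a small constant, fixed below, and take $\delta'$ from Lemma \ref{lem:cone}. Put $c_1=\min\{\delta',\ep_1,1/4\}$.

Let $X$ be a finite subset of $\{x\in B_{3/2}:r_u(x)<c_1r\}$ whose points have mutual distances at least $r$. Let $\mu=r^k\sum_{x\in X}\delta_x$. It suffices to show that $\mu(B_R(z))\le CR^k$ for $r\le R\le R_0$, with $C$ independent of $X$. For $E\in\R$ define
\[
M(E)=\sup_{z\in\R^n,\ r\le R\le R_0}R^{-k}\mu\big(\{x\in B_R(z):\ \W(x,16R)\le E\}\big).
\]
The function $M$ is finite and nondecreasing. By \eqref{eq:lower}, it vanishes for $E<-C_*$. By \eqref{eq:basic}, we need to bound it at some $E\le C$. It is therefore enough to prove that
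\begin{equation}\label{eq:rec}
M(E)\le C\big(M(E-\delta')+1\big)\qquad\text{for all }E,
\end{equation}
and to iterate this a bounded number of times.

We shall use the following fact. If $Y\subset X$ is covered by $J$ balls of radius $\rho\le R_0$, and $\W(\cdot,16\rho)\le E'$ on $Y$, then
\begin{equation}\label{eq:count}
\mu(Y)\le J\big(M(E')\rho^k+C(n)r^k\big).
\end{equation}
For $\rho\ge r$ this is the definition of $M$. For $\rho<r$ it follows from the separation of $X$.

Fix $z$ and $R\in[r,R_0]$, and let $Y=\{x\in X\cap B_R(z):\W(x,16R)\le E\}$. Let $Y_0$ be the set of $x\in Y$ with $\W(x,\eta R)<E-\delta$. By \eqref{eq:count} with $\rho=\eta R/16$,
\[
\mu(Y_0)\le C\big(M(E-\delta')+1\big)R^k .
\]
For $x\in Y\setminus Y_0$ let
\[
s(x)=\min\{s\in[r,R]:\ \W(x,\eta s)\ge E-\delta\}.
\]
Selecting points in order of decreasing $s(x)$, we find $x_i\in Y\setminus Y_0$, with $s_i=s(x_i)$, such that the balls $B_{s_i}(x_i)$ are disjoint and the balls $B_{2s_i}(x_i)$ cover $Y\setminus Y_0$. By Lemma \ref{lem:pack},
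\begin{equation}\label{eq:sum}
\sum_is_i^k\le C_0R^k .
\end{equation}

If $s_i=r$, then $\mu(B_{2s_i}(x_i))\le C(n)s_i^k$. If $s_i>r$, then $\W(x_i,\eta s_i)=E-\delta$, and Lemma \ref{lem:cone} applies. It shows that the points $y\in Y\cap B_{2s_i}(x_i)$ with $\W(y,\delta's_i)\ge E-\delta'$ are covered by $C(n)\tau^{1-k}$ balls of radius $\tau s_i$. To these points we apply \eqref{eq:count} with $E'=E$. To the other points of $Y\cap B_{2s_i}(x_i)$ we apply it with $\rho=\delta's_i/16$ and $E'=E-\delta'$. In all cases,
\[
\mu\big(Y\cap B_{2s_i}(x_i)\big)\le\Big(C(n)\tau M(E)+C\big(M(E-\delta')+1\big)\Big)s_i^k .
\]
Sum over $i$ using \eqref{eq:sum}, and take the supremum over $z$ and $R$. We get
\[
M(E)\le C(n)C_0\tau M(E)+C\big(M(E-\delta')+1\big).
\]
Choosing $\tau$ with $C(n)C_0\tau\le1/2$ gives \eqref{eq:rec}.
\end{proof}

\section{Proof of Theorems \ref{thm:int}, \ref{thm:vol} and \ref{thm:cpt} and Corollary \ref{cor:G}}\label{sec:proofs}

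For rectifiability we use the following criterion of Azzam and Tolsa \cite{AT}. Let $S\subset\R^n$ be a Borel set with $\cH^k(S)<\infty$, and let $\mu$ be the restriction of $\cH^k$ to $S$. If $\int_0^1\beta_\mu^2(x,s)\,ds/s<\infty$ for $\mu$-a.e. $x$, then $S$ is $k$-rectifiable.

\begin{proof}[Proof of Theorem \ref{thm:vol}]
First let $n\ge4$. By Proposition \ref{prop:cover},
\begin{equation}\label{eq:vol}
\Vol\{x\in B_{3/2}:\ r_u(x)<t\}\le Ct^3
\end{equation}
for $0<t\le c_1R_0$, and hence for all $t>0$. Since $r_u$ is $1$-Lipschitz, $T_r(\mathcal B_r(u))\cap B_1\subset\{r_u<2r\}$. This proves the volume estimate.

Let $\mu$ be the restriction of $\cH^k$ to $\sing(u)\cap B_{3/2}$. Letting $r\to0$ in Proposition \ref{prop:cover}, we get $\mu(B_R(z))\le CR^k$ for all $z$ and all $R\le R_0$. In particular $\mu(\R^n)\le C$. By \eqref{eq:basic}, \eqref{eq:lower} and \eqref{eq:F}, we have $\int_0^{R_0}F(y,2s)\,ds/s\le C$ for every $y\in\sing(u)\cap B_{3/2}$. Lemma \ref{lem:beta} and Fubini's theorem now give
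\[
\int\int_0^{R_0}\beta^2_\mu(x,s)\frac{ds}s\,d\mu(x)\le C\int\int_0^{R_0}\frac{\mu(B_s(y))}{s^k}F(y,2s)\frac{ds}s\,d\mu(y)\le C .
\]
So $\sing(u)\cap B_{3/2}$ is $k$-rectifiable.

If $n=3$, the function $U(x,x_4)=u(x)$ is a stationary solution in $B_4\subset\R^4$ with energy at most $8\Lambda$, and $r_U(x,x_4)=r_u(x)$. The cylinder $\{|x|<1,\ |x_4|<1\}$ lies in $B_{3/2}\subset\R^4$. Thus \eqref{eq:vol} for $U$ gives the volume estimate for $u$. The bound on $\cH^1(\sing(U)\cap B_{3/2})$ bounds the number of points of $\sing(u)\cap B_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Let $x\in B_1$ with $\rho=r_u(x)>0$, and let $\tilde u=u_{x,\rho}$. Then $0\le-\Delta\tilde u=e^{\tilde u}\le1$ in $B_1$. By Theorem \ref{thm:mor}, $\|\nabla\tilde u\|_{L^2(B_1)}\le C$. Interior estimates bound $\nabla\tilde u$ in $B_{1/2}$. They then bound $\nabla e^{\tilde u}$, and hence $\nabla^2\tilde u(0)$. Scaling back,
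\[
|\nabla u(x)|^2+|\nabla^2u(x)|+e^{u(x)}\le C\,r_u(x)^{-2}.
\]
By Theorem \ref{thm:vol}, $\|r_u^{-1}\|_{L^{3,\infty}(B_1)}\le C$, and the estimates follow. Since $\Delta u\in L^q(B_1)$ for $q<3/2$, we have $u\in W^{2,q}_\loc(B_1)$. So the pointwise Hessian used above agrees with the distributional one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cpt}]
After rescaling, the preceding results apply uniformly in $j$ on every ball compactly contained in $\Omega$. By \eqref{eq:jensen} and \eqref{eq:thetaD}, the means of $u_j$ on a fixed such ball are bounded above.

Suppose they tend to $-\infty$ along a subsequence. By Poincar\'e's inequality, $v_{u_j}(x,r)\to-\infty$ locally uniformly in $x$ for each fixed small $r$. Proposition \ref{prop:eps} then gives (1).

Otherwise $u_j$ is bounded in $H^1_\loc$. By Theorem \ref{thm:int}, it is bounded in $W^{2,q}_\loc$ for $q<3/2$. So along a subsequence $u_j\to u$ and $\nabla u_j\to\nabla u$ almost everywhere. The bounds of Theorem \ref{thm:int} and Vitali's theorem give the stated convergence of $\nabla u_j$ and $e^{u_j}$. Hence $u$ satisfies \eqref{eq:L} and \eqref{eq:stat}. If $x\notin\sing(u)$, then $v_u(x,r)\to-\infty$ as $r\to0$. Thus for some small $r$ and all large $j$, Proposition \ref{prop:eps} applies to $u_j$ at $x$. So $u_j$ is uniformly bounded above near $x$, and smooth convergence follows from elliptic estimates.
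\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:G}]
A solution of \eqref{eq:G} is positive. Testing with the first Dirichlet eigenfunction gives $\lambda\le\lambda_1(\Omega)$. Since $\Omega$ is star-shaped, Pohozaev's identity gives
\[
\lambda\int_\Omega ue^u=\int_\Omega|\nabla u|^2\le\frac{2n}{n-2}\,\lambda\int_\Omega(e^u-1)\le6\lambda\int_\Omega e^u .
\]
As $6e^u\le\frac12ue^u+6e^{12}$, we conclude that $\int_\Omega|\nabla u|^2\le12e^{12}\lambda_1(\Omega)|\Omega|$. The function $u+\log\lambda$ is a smooth, hence stationary, solution of \eqref{eq:L}. The estimate now follows from Theorem \ref{thm:int} and a covering of $\Omega'$.

If $\lambda_j\to\lambda>0$, then $u_j+\log\lambda_j$ is bounded below. So alternative (2) of Theorem \ref{thm:cpt} holds, and Theorem \ref{thm:vol} describes the singular set of the limit.
\end{proof}

\end{document}
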